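\documentclass{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb}
\usepackage{hyperref}
\hypersetup{hidelinks}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\N}{\mathbb N}
\newcommand{\E}{\mathcal E}
\newcommand{\ee}{\mathbf e}
\newcommand{\dd}{\,d}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\dwb}{\partial_{\bar w}}
\newcommand{\dzb}{\partial_{\bar z}}

\begin{document}
\title[Local solvability of overdetermined elliptic systems]{A counterexample to the local solvability of overdetermined elliptic systems}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We construct a first-order linear system on $\R^4$ which is elliptic, formally integrable and involutive, and for which the smooth Poincar\'e lemma fails. This disproves Spencer's conjecture. The system differs from one with constant coefficients by a term of order zero, which can be taken in any Gevrey class of order greater than one. At every point of a closed set, which may have positive measure, the local cohomology is infinite dimensional, and no nonzero formal solution of the homogeneous system is the Taylor series of a solution. The proof couples a flat coefficient to a holomorphic Euler operator. This produces a sequence of integral identities which the formal theory does not detect. We also give scalar counterexamples in each degree $q\ge1$ and each dimension at least $2q+2$.
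\end{abstract}
\maketitle

\section{Introduction}\label{sec:introduction}
A linear differential operator $D_0$ of order $\kappa$ between smooth vector bundles is \emph{elliptic} if its principal symbol is injective at every nonzero real covector. It is \emph{formally integrable} if, for every $r\ge\kappa$, the $r$-jets which satisfy $D_0u=0$ to order $r-\kappa$ form a vector bundle $\mathcal R_r$, and the projection $\mathcal R_{r+1}\to\mathcal R_r$ is onto. By the work of Quillen \cite{Quillen} and Goldschmidt \cite{Goldschmidt}, a formally integrable operator begins a complex
\begin{equation}\label{complex}
 \E_0\xrightarrow{\ D_0\ }\E_1\xrightarrow{\ D_1\ }\E_2\longrightarrow\cdots
\end{equation}
of sheaves of smooth sections which is \emph{formally exact}: the induced complexes of jets at each point are exact in positive degrees. Thus $D_0u=f$ has a formal power series solution at every point precisely when $D_1f=0$.

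The local solvability problem asks whether $D_1f=0$ also gives a smooth solution near every point. Lewy's example \cite{Lewy} shows that some hypothesis is needed. \emph{Spencer's conjecture} asserts that ellipticity suffices, that is, that \eqref{complex} is exact whenever $D_0$ is elliptic and formally integrable; see \cite{Spencer}, \cite[Chapter~X]{BCGGG} and \cite{Tarkhanov}. Exactness is known for constant coefficients, by the theorem of Ehrenpreis and Malgrange \cite[Section~7.6]{HormanderSCV}, and for elliptic operators with real-analytic coefficients \cite{Spencer,AN}. For smooth coefficients it is known under further conditions, such as the $\delta$-estimate, which make the $D$-Neumann problem solvable \cite{Sweeney,MacKichan}. Pli\'s \cite{Plis} found a smooth determined elliptic equation with no solution in a given ball. Such an equation is still solvable in all sufficiently small balls, so it does not contradict the conjecture. The recent smooth counterexamples in \cite{Curry,OpenAI} concern equations which are not elliptic. To our knowledge the conjecture has remained open. We show that it is false.

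Below, $(w,z)$ are the coordinates on $\C^2=\R^4$, and $dA$ is area measure in the $w$-plane. We write $\E$ for the sheaf of smooth complex functions, and $\N=\{0,1,\dots\}$. A function is \emph{flat} at a point if it vanishes there with all its derivatives. For $\sigma>1$, the Gevrey class $G^\sigma$ consists of the functions which satisfy $|\partial^\gamma f|\le C^{|\gamma|+1}(|\gamma|!)^\sigma$ on each compact set. It contains cutoff functions, and it is preserved by products, differentiation and real-analytic changes of coordinates.

\begin{theorem}\label{main}
Let $\sigma>1$, and let $K\subset\C$ be a nonempty closed set with empty interior. There exist an integer $d$, strictly lower triangular constant $d\times d$ matrices $N_0,N_1,N_2$, a vector $\ee\in\C^d$, and a matrix function $V\in G^\sigma(\C^2)$, holomorphic in $z$ and flat on $K\times\C$, such that the operators
\begin{equation}\label{system}
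 \begin{gathered}
 R=\dwb+N_1\partial_w+N_2\partial_z+N_0+V(w,z),\\
 D_0u=(\dzb u,Ru),\qquad D_1(g,f)=\dzb f-Rg
 \end{gathered}
\end{equation}
have the following properties.
\begin{enumerate}
\item[(i)] The operator $D_0$ is elliptic, formally integrable and involutive. The complex
\begin{equation}\label{ourcomplex}
 \E^d\xrightarrow{\ D_0\ }\E^{2d}\xrightarrow{\ D_1\ }\E^d\longrightarrow0
\end{equation}
is elliptic and formally exact.
\item[(ii)] The compatible system
\begin{equation}\label{nosolution}
 \dzb u=0,\qquad Ru=e^z\ee
\end{equation}
has no distribution solution near any point of $K\times\C$. More generally, at each such point the germs $(0,e^{bz}\ee)$, $b>0$, are linearly independent in $\ker D_1/\operatorname{im}D_0$.
\item[(iii)] Every solution of $D_0u=0$ on an open set $\Omega$ is flat on $\Omega\cap(K\times\C)$.
\end{enumerate}
\end{theorem}

Parts (i) and (ii) disprove Spencer's conjecture. The conclusion does not depend on the choice of $D_1$. Indeed, \eqref{nosolution} has a formal solution at every point, so its right-hand side is annihilated by every differential operator $D'$ with $D'D_0=0$. The theorem also limits the known positive results. Analyticity of the coefficients cannot be weakened to any Gevrey condition of order greater than one, and constant coefficients cannot be weakened to a constant principal part. The complement of $K$ may have arbitrarily small area.

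Part (iii) shows that the Cartan--K\"ahler theorem fails for smooth involutive elliptic systems, even linear ones. At a point of $K\times\C$, the formal solutions of $D_0u=0$ depend on $d$ arbitrary power series in two variables, but no nonzero jet of any order belongs to an actual solution. Real examples are obtained by regarding $\C^d$ as $\R^{2d}$.

The mechanism is easiest to see for a scalar equation. We start from a compactly supported solution $\psi(w)$ of an elliptic equation with principal part $\dwb^m$. Rescaled copies $\psi_k$ are placed in disjoint discs which accumulate on $K$. The lower-order coefficients of their equations blow up as the discs shrink. We divide the $k$th set of coefficients by a large integer $\ell_k$, so that their sum is smooth and flat on $K$, and we multiply by the Euler operator $z\partial_z$. On the Taylor coefficient of $z^{\ell_k}$, the Euler operator restores the factor $\ell_k$. Integration against $\psi_k$ then gives a necessary condition for solvability. Every neighborhood of a point of $K$ contains infinitely many of the discs, so shrinking the neighborhood does not remove these conditions.

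The idea comes from Zhang's counterexample to the existence of conformal normal metrics \cite{Zhang}. There a flat perturbation enters an equation built from the Euler operator $r\partial_r$. Each indicial root $\mu_\ell$ gives an integral identity, by pairing with a solution of size $r^{-\mu_\ell}$. The modes can be solved one at a time, but the identities for large $\ell$ rule out a solution on a fixed neighborhood. Zhang's equation is singular at the base point. Our observation is that the additional equation $\dzb u=0$ allows an Euler operator to be placed among the lower-order terms of a regular elliptic system. Two other ingredients are classical. The function $\psi$ is obtained by the nonuniqueness method of Cohen and Pli\'s \cite{Plis}, \cite[Section~13.6]{HormanderII}; we give a complete proof of the version needed here. The use of a sequence of disjoint perturbations to force derivatives to vanish, as in part (iii), goes back to Nirenberg \cite{Nirenberg}.

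Section~\ref{sec:proof} contains the proof of Theorem~\ref{main}. In Section~\ref{sec:degrees} we treat scalar systems, higher degrees and higher dimensions, and we locate the step at which a solution by power series in $z$ breaks down.

\section{Proof of Theorem~\ref{main}}\label{sec:proof}
Fix $\sigma$ and $K$, and choose $\tau$ with $1<\tau<\sigma$. For a smooth function of $w$, put
\begin{equation}\label{norm}
 \|f\|_\sigma=\sup_{\gamma\in\N^2}\ \sup_{w\in\C}
 \frac{|\partial^\gamma f(w)|}{(|\gamma|!)^\sigma},
 \qquad \partial^\gamma=\dwb^{\gamma_1}\partial_w^{\gamma_2}.
\end{equation}
This norm is finite for every compactly supported $f\in G^\tau$.

\subsection{The formal theory}\label{sec:formal}
The Koszul complex of commuting operators $P_1,\dots,P_b$ on a vector space $X$ is $X\otimes\bigwedge^\bullet\C^b$, with differential $\sum_aP_a\otimes(\epsilon_a\wedge\cdot)$. Here $\epsilon_a$ is the standard basis. The complex is exact if one of the $P_a$ is invertible.

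\begin{lemma}\label{lem:formal}
Let $P_1,\dots,P_b$ be commuting $d\times d$ differential operators of order $\kappa$ with smooth coefficients. Suppose that their principal parts have constant coefficients, and that the Koszul complex of these principal parts on $\C^d$-valued polynomials is exact in positive degrees. Then the Koszul complex of $P_1,\dots,P_b$ is formally exact, and $u\mapsto(P_1u,\dots,P_bu)$ is formally integrable.
\end{lemma}

\begin{proof}
Fix a point, and let $J^r$ be the space of $r$-jets of $\C^d$-valued functions there, with $J^r=0$ for $r<0$. The operators induce a complex $\mathcal K_r$ whose term of degree $q$ is $J^{r-\kappa q}\otimes\bigwedge^q\C^b$. The projection $\mathcal K_r\to\mathcal K_{r-1}$ is onto. In degree $q$, its kernel consists of homogeneous polynomials of degree $r-\kappa q$, and only the principal parts act on it. This kernel is a direct summand of the polynomial complex, so it is exact in positive degrees. Its cohomology in degree zero is the space $\mathfrak g_r$ of homogeneous polynomials of degree $r$ annihilated by all the principal parts.

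The long exact sequence gives $H^q(\mathcal K_r)\cong H^q(\mathcal K_{r-1})$ for $q\ge1$. These groups vanish because $\mathcal K_{-1}=0$. It also gives an exact sequence
\[
 0\longrightarrow\mathfrak g_r\longrightarrow H^0(\mathcal K_r)
 \longrightarrow H^0(\mathcal K_{r-1})\longrightarrow0.
\]
Since $H^0(\mathcal K_r)$ is the fiber of $\mathcal R_r$, the fibers have constant dimension and the projections are onto.
\end{proof}

We now prove part (i), for arbitrary strictly lower triangular matrices $N_0,N_1,N_2$ and an arbitrary smooth $V$ which is holomorphic in $z$. The operators $\dzb$ and $R$ commute, and \eqref{ourcomplex} is their Koszul complex. At the real covector $\omega\,dw+\bar\omega\,d\bar w+\zeta\,dz+\bar\zeta\,d\bar z$, their symbols are
\[
 \bar\zeta I,\qquad \bar\omega I+\omega N_1+\zeta N_2.
\]
The first is invertible if $\zeta\ne0$, and the second is invertible if $\omega\ne0$. Hence $D_0$ and the complex are elliptic.

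Put $B=N_1\partial_w+N_2\partial_z$. On each polynomial in $w,z,\bar w,\bar z$, the series $e^{\bar wB}$ is a finite sum. This operator preserves degrees and commutes with $\dzb$, and
\[
 e^{\bar wB}(\dwb+B)e^{-\bar wB}=\dwb.
\]
The Koszul complex of the principal parts is therefore isomorphic to the polynomial de Rham complex in $\bar w,\bar z$, with $w,z$ as parameters. Thus Lemma~\ref{lem:formal} applies. Moreover, $\mathfrak g_r$ consists of the polynomials $e^{-\bar wB}h(w,z)$ with $h$ homogeneous of degree $r$, so $\dim\mathfrak g_r=d(r+1)$.

For $u\in\mathfrak g_1$, the derivatives along $\operatorname{Re}w$ and $\operatorname{Re}z$ are $(I-N_1)u_w-N_2u_z$ and $u_z$. These can be prescribed freely, and they determine $u$. The Cartan characters of a flag beginning with these two directions are thus $(d,d,0,0)$. Since $\dim\mathfrak g_2=d+2d$, Cartan's test shows that $D_0$ is involutive.

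\subsection{The compactly supported solution}\label{sec:plis}
The next lemma is a variant of the example of Pli\'s \cite{Plis}. We need a constant principal part, no terms of order $m-1$, and Gevrey coefficients.

\begin{lemma}\label{lem:plis}
There exist an integer $m$, a function $\psi\in C^\infty(\C)$, and functions $a_{ij}\in G^\tau(\C)$, all compactly supported in the open unit disc, such that
\begin{equation}\label{psi}
 \dwb^m\psi=\sum_{i+j\le m-2}a_{ij}\,\dwb^i\partial_w^j\psi,
 \qquad \int\psi\dd A>0,\qquad \psi=1\ \text{near }0.
\end{equation}
\end{lemma}

\begin{proof}
Choose an integer $p\ge4$ and a number $\tau_0>1$ with $\tau_0+2/(p-3)\le\tau$, and put $m=3p+2$. For $w\ne0$, write $w=e^{-s-i\theta}$ and set
\[
 \begin{gathered}
 L=\partial_s+i\partial_\theta=-2\bar w\dwb,\qquad T=-i\partial_\theta,\\
 \Lambda=\prod_{j=0}^{m-1}(L+2j)=(-2\bar w)^m\dwb^m.
 \end{gathered}
\]
We use the model operator
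\begin{equation}\label{model}
 P=\Lambda-T^{m-4}\bigl(L+2T(s^pT-1)\bigr).
\end{equation}
Note that $P-\Lambda$ has order $m-2$. In this proof $n$ is a large integer, and the constants do not depend on $n$.

\smallskip
\emph{Step 1: a single mode.} Put
\[
 \nu=\nu_n=n^p,\qquad M=M_n=n^{p-3},\qquad y=y_n=n^2(s-1/n).
\]
Consider $\phi=\exp\bigl(\nu(s+i\theta)+MG(y)\bigr)$, where $G$ is a polynomial, and let $g=G'$. For a function $h(y)$ we have
\[
 T(h\phi)=\nu h\phi,\qquad L(h\phi)=n^{p-1}(M^{-1}h'+gh)\phi.
\]
Also $\nu s^p=(1+y/n)^p$, and $p(m-4)+p-1=(p-1)m+1$ by the choice of $m$. Therefore
\begin{equation}\label{riccati}
 P\phi=n^{(p-1)m+1}\bigl(g_0+n^{-1}\mathcal F(g)-g\bigr)\phi,
\end{equation}
where
\[
 g_0=-2n\bigl((1+y/n)^p-1\bigr),\qquad
 \mathcal F(g)=\prod_{j=0}^{m-1}\bigl(M^{-1}\partial_y+g+2jn^{1-p}\bigr)1.
\]
On the complex disc $|y|\le4$ we have $g_0=-2py+O(1/n)$.

The expression $\mathcal F(g)$ is a polynomial of degree $m$, with bounded coefficients, in the quantities $(M^{-1}\partial_y)^jg$ for $j<m$. Let $\Delta_l=\{y\in\C:|y|<4-l/M\}$ for $0\le l\le M+1$. Suppose that $l\le M$ and that the polynomials $g,\tilde g$ are bounded by $8p+2$ on $\Delta_l$. Cauchy's estimates on discs of radius $1/M$ give
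\[
 \sup_{\Delta_{l+1}}|\mathcal F(g)|\le C,\qquad
 \sup_{\Delta_{l+1}}|\mathcal F(g)-\mathcal F(\tilde g)|
 \le C\sup_{\Delta_l}|g-\tilde g|,
\]
with $C$ independent of $l$. Define polynomials by $g_{l+1}=g_0+n^{-1}\mathcal F(g_l)$. For large $n$, induction on $l$ yields
\[
 |g_{l+1}-g_0|\le C/n,\qquad |g_{l+1}-g_l|\le(C/n)^{l+1}
 \qquad\text{on }\Delta_{l+1},\quad 0\le l\le M.
\]
Take $g=g_M$, and call the resulting function $\phi_n$. Since $M\ge n$, \eqref{riccati} shows that, for large $n$ and complex $|y|\le2$,
\begin{equation}\label{residual}
 P\phi_n=\rho_n(y)\phi_n,\qquad |\rho_n|\le e^{-M},\qquad g=-2py+O(1/n).
\end{equation}
Here $\rho_n$ is a polynomial.

It remains to fix the constant term of $G$. Put $E(s)=-s^{1-p}/(p-1)$, and require $\nu s+MG-E$ to vanish at $y=0$. Its derivative in $y$ is
\[
 n^{p-2}\bigl(1-(1+y/n)^{-p}\bigr)+Mg=M\bigl(-py+O(1/n)\bigr).
\]
Thus, for complex $|y_n|\le2$,
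\begin{equation}\label{gaussian}
 \phi_n=\exp\Bigl(E(s)+i\nu_n\theta-\frac p2M_ny_n^2+O(M_n/n)\Bigr),
\end{equation}
where the error term depends only on $s$.

\smallskip
\emph{Step 2: the sum of the modes.} For bounded $y_n$ we have
\[
 \begin{gathered}
 y_{n\pm1}=y_n\pm1+O(1/n),\qquad M_{n\pm1}=M_n\bigl(1+O(1/n)\bigr),\\
 |\nu_{n\pm1}-\nu_n|=pM_nn^2\bigl(1+O(1/n)\bigr).
 \end{gathered}
\]
Hence \eqref{gaussian} gives, for complex $|y_n|\le7/8$,
\[
 \frac{\phi_n}{\phi_{n\pm1}}
 =\exp\Bigl(i(\nu_n-\nu_{n\pm1})\theta
       +pM_n\bigl(\tfrac12\pm y_n\bigr)+O(M_n/n)\Bigr).
\]
Let $Z_n^\pm$ be the real strip $2/3\le\mp y_n\le3/4$. On it, $\frac12\pm y_n\le-\frac16$. If each of the variables $y_n$ and $n^2\theta$ is moved by at most $1/24$ in the complex plane, the real part of the exponent is still at most $-pM_n/12+O(M_n/n)$. Since $p\ge4$, it follows that
\begin{equation}\label{ratio}
 |\phi_n/\phi_{n\pm1}|\le e^{-M_n/4}
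\end{equation}
on this complex neighborhood of $Z_n^\pm$, for large $n$.

Choose $\chi\in G^{\tau_0}(\R)$ equal to one on $[-2/3,2/3]$ and supported in $[-3/4,3/4]$. Choose $\tilde\chi\in G^{\tau_0}(\R)$ equal to one on $[-3/4,3/4]$ and supported in $[-1,1]$. Fix a large $n_0$. Let $\psi_*\ge0$ be a $G^{\tau_0}$ function of $s$ which is zero for $y_{n_0}\le1/4$ and one for $y_{n_0}\ge1/2$. Set
\[
 \psi_n=\chi(y_n)\phi_n,\qquad \psi=\psi_*+\sum_{n\ge n_0}\psi_n.
\]
On the support of $\psi_n$ we have $E(s)\le-cn^{p-1}$ with $c>0$. By \eqref{gaussian}, each fixed derivative of $\psi_n$ is bounded by a power of $n$ times $e^{-cn^{p-1}/2}$. Thus $\psi$ is smooth. It is zero for $s\le0$ and one for $s\ge1$, so it defines a smooth function on $\C$ which is supported in $|w|\le1$ and equals one near $0$. Each $\psi_n$ has mean zero in $\theta$. Hence $\int\psi\dd A=\int\psi_*\dd A>0$.

We regard $\psi_*$ as the mode $\psi_{n_0-1}$, and accordingly redefine $\nu_{n_0-1}=0$ and $\phi_{n_0-1}=1$. For $n\ge n_0$, only the modes $n-1,n,n+1$ are present on $|y_n|\le1$. Therefore
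\begin{equation}\label{projection}
 \psi_n=\Pi_n\psi\quad\text{on }|y_n|\le1,\qquad
 \Pi_n=\frac{(T-\nu_{n-1})(T-\nu_{n+1})}{(\nu_n-\nu_{n-1})(\nu_n-\nu_{n+1})}.
\end{equation}
Put also $\Pi_{n_0-1}=1-T/\nu_{n_0}$. On $Z_n^\pm$ the cutoff of the mode $n\pm1$ equals one, and so
\begin{equation}\label{neighbor}
 \phi_{n\pm1}=\Pi_{n\pm1}\psi\quad\text{on }Z_n^\pm\qquad(n\ge n_0).
\end{equation}

\smallskip
\emph{Step 3: the coefficients.} By \eqref{residual} and the Leibniz rule,
\[
 P\psi_n=\rho_n\psi_n+\sum_{j=1}^m\chi^{(j)}(y_n)c_{n,j}(y_n)\phi_n,
\]
where the $c_{n,j}$ are polynomials bounded by a fixed power of $n$ on the complex disc $|y_n|\le1$. The last sum is supported in $Z_n^+\cup Z_n^-$. Write it as $(c_n^++c_n^-)\phi_n$, with $c_n^\pm$ supported in $Z_n^\pm$. Equations \eqref{projection} and \eqref{neighbor} give
\[
 P\psi_n=\tilde\chi(y_n)\rho_n\,\Pi_n\psi
   +\sum_\pm c_n^\pm\frac{\phi_n}{\phi_{n\pm1}}\,\Pi_{n\pm1}\psi
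 =:\sum_{j=0}^2b_{n,j}T^j\psi.
\]
The function $P\psi_*$ is supported in $1/4\le y_{n_0}\le1/2$, where it equals $(P\psi_*/\phi_{n_0})\Pi_{n_0}\psi$. This defines $b_{n_0-1,j}$ in the same way. Every $b_{n,j}$ is a $G^{\tau_0}$ function with compact support in $s>0$.

Let $n>n_0$, and use the variables $(y_n,n^2\theta)$. Then $b_{n,j}$ is a sum of a bounded number of products of two factors. The first factor belongs to a fixed finite set of compactly supported $G^{\tau_0}$ functions of $y_n$. By \eqref{residual} and \eqref{ratio}, the second is holomorphic and $O(e^{-M_n/5})$ within distance $1/24$ of the support of the first. Cauchy's estimates yield
\[
 |\partial_{s,\theta}^\gamma b_{n,j}|
 \le C^{|\gamma|+1}(|\gamma|!)^{\tau_0}n^{2|\gamma|}e^{-M_n/5}.
\]
Raise the inequality $M^le^{-cM}\le c^{-l}l!$ to the power $2/(p-3)$, with $c=(p-3)/20$. This gives $n^{2l}e^{-M_n/10}\le C^l(l!)^{2/(p-3)}$. Consequently
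\[
 |\partial_{s,\theta}^\gamma b_{n,j}|\le C^{|\gamma|+1}(|\gamma|!)^\tau e^{-M_n/10}.
\]
The sums $b_j=\sum_{n\ge n_0-1}b_{n,j}$ therefore belong to $G^\tau$ on the whole cylinder, and
\[
 \Lambda\psi=T^{m-4}\bigl(L+2T(s^pT-1)\bigr)\psi+\sum_{j=0}^2b_jT^j\psi.
\]

The left side is supported in $0\le s\le1$. Multiply the identity by a $G^\tau$ function of $s$ which equals one there and has compact support in $(-1/2,2)$. Then divide by $(-2\bar w)^m$ and return to the coordinate $w$. We obtain \eqref{psi} with all supports in $|w|<2$. A dilation moves them into the unit disc.
\end{proof}

\subsection{The singular solutions of the transposed system}\label{sec:singular}
Let $\mathcal I=\{(i,j,l)\in\N^3:i+j+l\le m-1\}$, ordered so that $i$ is nondecreasing. Put $d=|\mathcal I|$ and identify $\C^d$ with $\C^{\mathcal I}$. Let $\ee$ and $\ee'$ be the basis vectors with indices $(0,0,0)$ and $(m-1,0,0)$. Define $S=S_0+S_1\partial_w+S_2\partial_z$ by
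\[
 (S\Psi)_{i,j,l}=
 \begin{cases}
 \Psi_{i+1,j,l},&i+j+l<m-1,\\
 \partial_w\Psi_{i+1,j-1,l},&i+j+l=m-1,\ j\ge1,\\
 \partial_z\Psi_{i+1,0,l-1},&i+l=m-1,\ j=0,\ l\ge1,\\
 0,&(i,j,l)=(m-1,0,0).
 \end{cases}
\]
The constant matrices $S_0,S_1,S_2$ are strictly upper triangular. If $\Theta$ is a distribution on $\C^2$ and $\Psi_{i,j,l}=\dwb^i\partial_w^j\partial_z^l\Theta$, then
\begin{equation}\label{reduction}
 (\dwb-S)\Psi=(\dwb^m\Theta)\,\ee'.
\end{equation}
We take
\[
 \begin{gathered}
 N_0=S_0^t,\qquad N_1=-S_1^t,\qquad N_2=-S_2^t,\\
 R_0=\dwb+N_1\partial_w+N_2\partial_z+N_0.
 \end{gathered}
\]
Thus $-R_0$ is the transpose of $\dwb-S$ for the bilinear pairing between distributions and functions.

Suppose that a closed disc $B_k=\{|w-w_k|\le r_k\}$, a point $z_k\in\C$ and an integer $\ell_k\ge1$ are given. They will be chosen in the next subsection. The functions
\begin{equation}\label{scaled}
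 \psi_k(w)=\psi\Bigl(\frac{w-w_k}{r_k}\Bigr),\qquad
 a_{ij}^k(w)=r_k^{i+j-m}a_{ij}\Bigl(\frac{w-w_k}{r_k}\Bigr)
\end{equation}
are supported in the interior of $B_k$ and satisfy the equation in \eqref{psi}. From here on, $\psi_k$ always denotes this rescaled function. Define a compactly supported distribution $\Theta_k$ on $\C^2$ by
\begin{equation}\label{Theta}
 \ip{\Theta_k}{\varphi}=\int\psi_k(w)\,(\partial_z^{\ell_k-1}\varphi)(w,z_k)\dd A.
\end{equation}
At $z=z_k$ we have $\partial_z^{\ell_k}\bigl((z-z_k)\varphi\bigr)=\ell_k\partial_z^{\ell_k-1}\varphi$. Hence $\Theta_k$ is an eigenvector of the Euler operator:
\begin{equation}\label{euler}
 (z-z_k)\partial_z\Theta_k=-\ell_k\Theta_k.
\end{equation}
Combining \eqref{psi} with \eqref{euler}, we find
\[
 \dwb^m\Theta_k=\sum_{i+j\le m-2}a_{ij}^k\,\dwb^i\partial_w^j\Theta_k
 =-\frac{z-z_k}{\ell_k}\sum_{i+j\le m-2}a_{ij}^k\,\dwb^i\partial_w^j\partial_z\Theta_k.
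\]
Let $\Psi_k$ be the vector of derivatives of $\Theta_k$, as in \eqref{reduction}. Define the matrix $A_k(w)$ by
\[
 A_kv=\Bigl(\sum_{i+j\le m-2}a_{ij}^kv_{i,j,1}\Bigr)\ee'\qquad(v\in\C^d).
\]
It does not depend on $\ell_k$. By \eqref{reduction},
\[
 \Bigl(\dwb-S+\frac{z-z_k}{\ell_k}A_k\Bigr)\Psi_k=0.
\]
Transposing, we obtain
\begin{equation}\label{annihilate}
 \Bigl\langle\Psi_k,\Bigl(R_0-\frac{z-z_k}{\ell_k}A_k^t\Bigr)u\Bigr\rangle=0
\end{equation}
for every $u$ which is smooth near $B_k\times\{z_k\}$.

\subsection{The flat perturbation}\label{sec:perturbation}
Each disc receives a label in the countable set $\mathcal L=\{*\}\cup(\mathcal I\times\N^2)$. The label $*$ is used for part (ii), and the other labels for part (iii). Let $Y$ be a countable dense subset of $K\times\C$. Take a sequence $\bigl((w_k',z_k),\lambda_k\bigr)_{k\ge1}$ in $Y\times\mathcal L$ in which every element occurs infinitely often. Choose the closed discs successively so that
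\[
 B_k\subset\{|w-w_k'|<1/k\}\setminus(K\cup B_1\cup\dots\cup B_{k-1}).
\]
The open set on the right is nonempty, because $w_k'\in K$ lies outside the earlier discs and $K$ has empty interior. By construction, for every $(w_0,z_0)\in K\times\C$ and every $\lambda\in\mathcal L$, there is a subsequence along which
\begin{equation}\label{accumulate}
 \lambda_k=\lambda,\qquad (w_k,z_k)\to(w_0,z_0),\qquad r_k\to0.
\end{equation}

Choose $\beta_k\in G^\tau(\C)$ with $\beta_k\ge0$ and $\int\beta_k\dd A=1$, supported where $\psi_k=1$. Define the matrix function $W_k$ by
\[
 W_kv=
 \begin{cases}
 0,&\lambda_k=*,\\
 (z-z_k)^{\ell_k-1}(\partial^\gamma\beta_k)(w)\,v_\alpha\,\ee,
   &\lambda_k=(\alpha,\gamma).
 \end{cases}
\]
Set
\begin{equation}\label{V}
 V_k=-\frac{z-z_k}{\ell_k}A_k^t+\varepsilon_kW_k,\qquad V=\sum_{k\ge1}V_k.
\end{equation}
The norms $\|A_k\|_\sigma$ and $\|\partial^\gamma\beta_k\|_\sigma$ are finite. We can therefore choose first $\ell_k\ge k$ large, and then $\varepsilon_k>0$ small, so that
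\[
 \sup_{|z|\le k}\|V_k(\cdot,z)\|_\sigma\le2^{-k}.
\]
Each $V_k$ is a polynomial in $z$, and the series converges in the norm \eqref{norm}, locally uniformly in $z$. By Cauchy's estimates in $z$, it converges in $C^\infty(\C^2)$ to a function of class $G^\sigma$ which is holomorphic in $z$. Every partial sum vanishes near $K\times\C$, so $V$ is flat there. This completes the definition of $R=R_0+V$.

\subsection{The integral identity and its consequences}\label{sec:moments}
The discs are disjoint, so $V=V_k$ near the support of $\Psi_k$. Let $u$ be smooth near $B_k\times\{z_k\}$. By \eqref{annihilate} and \eqref{V}, we have $\ip{\Psi_k}{Ru}=\varepsilon_k\ip{\Psi_k}{W_ku}$. The $\ee$-component of $\Psi_k$ is $\Theta_k$, and $\psi_k=1$ on the support of $\beta_k$. Thus \eqref{Theta} and integration by parts give
\begin{equation}\label{moment}
 \ip{\Psi_k}{Ru}=
 \begin{cases}
 0,&\lambda_k=*,\\[2pt]
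 \displaystyle(-1)^{|\gamma|}\varepsilon_k(\ell_k-1)!
   \int\beta_k(w)\,\partial^\gamma u_\alpha(w,z_k)\dd A,
   &\lambda_k=(\alpha,\gamma).
 \end{cases}
\end{equation}

To prove part (ii), let
\[
 h(z)=\sum_{j=1}^Jc_je^{b_jz},\qquad 0<b_1<\dots<b_J,\qquad c_J\ne0.
\]
Then $D_1(0,h\ee)=0$. Suppose that a distribution $u$ satisfies $D_0u=(0,h\ee)$ near a point $(w_0,z_0)\in K\times\C$. Since $D_0$ is elliptic, $u$ is smooth. Take a subsequence as in \eqref{accumulate} with $\lambda=*$. For large $k$ in this subsequence, $B_k\times\{z_k\}$ lies in the domain of $u$, and \eqref{moment} becomes
\[
 0=\ip{\Theta_k}{h}=h^{(\ell_k-1)}(z_k)\,r_k^2\int\psi\dd A.
\]
Hence $h^{(\ell_k-1)}(z_k)=0$. But $\ell_k\to\infty$, so
\[
 b_J^{1-\ell_k}h^{(\ell_k-1)}(z_k)\longrightarrow c_Je^{b_Jz_0}\ne0.
\]
This contradiction proves part (ii).

For part (iii), let $D_0u=0$ on $\Omega$, and let $(w_0,z_0)\in\Omega\cap(K\times\C)$. Again $u$ is smooth. Given $\alpha\in\mathcal I$ and $\gamma\in\N^2$, take a subsequence as in \eqref{accumulate} with $\lambda=(\alpha,\gamma)$. For large $k$ in this subsequence, \eqref{moment} gives
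\[
 \int\beta_k(w)\,\partial^\gamma u_\alpha(w,z_k)\dd A=0.
\]
The measures $\beta_k\dd A$ are probability measures whose supports shrink to $w_0$. In the limit we get $\partial^\gamma u_\alpha(w_0,z_0)=0$. For fixed $w_0$, this holds for all $z_0$ in an open set, so it may be differentiated in $z_0$ and $\bar z_0$. Thus $u$ is flat at $(w_0,z_0)$, and Theorem~\ref{main} is proved.

\section{The failure of the Poincar\'e lemma in every degree}\label{sec:degrees}
The matrices in Theorem~\ref{main} serve only to make the system first order. If higher order is allowed, one unknown function is enough, and the construction extends to all degrees. For $q=1$, the next theorem gives a counterexample in every dimension at least four.

\begin{theorem}\label{degrees}
Let $\sigma>1$, $q\ge1$ and $n\ge2q+2$. There exist commuting scalar operators on $\R^n$, all of the same order, with constant principal parts and coefficients in $G^\sigma$, such that the following holds. Their Koszul complex is elliptic and formally exact, its first operator is formally integrable, and it is not exact in degree $q$ on germs of smooth functions at $0$.
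\end{theorem}

\begin{proof}
Take disjoint closed discs $B_k\subset\C\setminus\{0\}$ which converge to $0$, and define $\psi_k$ and $a_{ij}^k$ by \eqref{scaled}. For a function $v(w)$, put
\[
 Q_kv=-\sum_{i+j\le m-2}(-1)^{m+i+j}\dwb^i\partial_w^j(a_{ij}^kv).
\]
By \eqref{psi} and integration by parts,
\begin{equation}\label{scalarmoment}
 \int\psi_k\,(\dwb^m+Q_k)v\dd A=0
\end{equation}
for every $v$ which is smooth near $B_k$. Choose integers $\ell_k\ge k$ so large that each coefficient of $Q_k/\ell_k$ has norm \eqref{norm} at most $2^{-k}$. Then $Q=\sum_kQ_k/\ell_k$ has order at most $m-2$. Its coefficients belong to $G^\sigma$ and are flat at $0$, and $\ell_kQ=Q_k$ on $B_k$.

Use coordinates $(w_1,\dots,w_q,z,t)$ on $\R^n=\C^{q+1}\times\R^{n-2q-2}$, and let $Q^{(a)}$ denote $Q$ acting in the variable $w_a$. Consider the operators
\begin{equation}\label{scalar}
 P_a=\partial_{\bar w_a}^m+Q^{(a)}z\partial_z\quad(1\le a\le q),
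\end{equation}
together with $\dzb^m$ and all the $\partial_{t_j}^m$. These operators commute. Their principal parts are $\partial_{\bar w_a}^m$, $\dzb^m$ and $\partial_{t_j}^m$. The symbols have no common nonzero real zero, so the Koszul complex is elliptic. Each principal part acts in a separate variable and is onto on polynomials in that variable. By the K\"unneth formula, their Koszul complex on polynomials is exact in positive degrees. Lemma~\ref{lem:formal} now gives the formal assertions.

The cochain $e^z\,\epsilon_1\wedge\dots\wedge\epsilon_q$ is closed, because $\dzb^m$ and $\partial_{t_j}^m$ annihilate $e^z$. If it were exact near $0$, there would be smooth functions $u_a$ with
\[
 e^z=\sum_{a=1}^qP_au_a
\]
on a neighborhood of $0$. For large $k$, apply the functional
\[
 \varphi\longmapsto\int_{\C^q}\psi_k(w_1)\cdots\psi_k(w_q)\,
   (\partial_z^{\ell_k}\varphi)(w_1,\dots,w_q,0,0)\dd A(w_1)\cdots dA(w_q).
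\]
At $z=0$ we have
\[
 \partial_z^{\ell_k}P_au_a
 =\bigl(\partial_{\bar w_a}^m+\ell_kQ^{(a)}\bigr)\partial_z^{\ell_k}u_a.
\]
By \eqref{scalarmoment} in the variable $w_a$, the functional annihilates each $P_au_a$. Its value on $e^z$ is $(\int\psi_k\dd A)^q>0$, which is a contradiction.
\end{proof}

If only smooth coefficients are required, one may take $p=4$ in Lemma~\ref{lem:plis}. The simplest counterexample is then the pair of scalar equations
\[
 \dzb u=0,\qquad \dwb^{14}u+Q\,z\partial_zu=e^z.
\]
It shows where the natural attempt at a solution fails. Substituting $u=\sum_\ell u_\ell(w)z^\ell$ gives
\[
 (\dwb^{14}+\ell Q)u_\ell=1/\ell!\qquad(\ell\ge0).
\]
Each of these is a determined elliptic equation, so any finite number of them can be solved on a common disc about $0$. However, \eqref{scalarmoment} shows that the equation with $\ell=\ell_k$ has no solution on an open disc containing $B_k$. No disc works for all $\ell$.

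Two questions remain open here. Our construction uses two real variables for the compactly supported solution and two more for the Euler operator.

\begin{question}\label{dimension-question}
Is the complex \eqref{complex} exact for every formally integrable elliptic operator with smooth coefficients on a manifold of dimension three?
\end{question}

The set $K\times\C$ in Theorem~\ref{main} may be large in measure, but it has empty interior.

\begin{question}\label{generic-question}
Let $D_0$ be a formally integrable elliptic operator with smooth coefficients. Is there always a dense open set on which \eqref{complex} is exact?
\end{question}

\end{document}
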